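\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\chr}{char}

\title{Semicontinuity of volumes and of asymptotic cohomology via Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jiao proved that the volume of a divisor is Zariski upper semicontinuous in flat projective families of varieties in characteristic zero. We prove this for every proper flat family over a Noetherian base, with no condition on the fibres or on the characteristic. For projective families over a variety, we show that the locus where the volume jumps by at least $\varepsilon$ lies in a hypersurface of degree $O(\varepsilon^{-2})$, and we prove an arithmetic analogue. Over any field we extend semicontinuity to all of K\"uronya's asymptotic cohomological functions $\hat h^i$. We also settle the question whether the upper limit defining $\hat h^i$ is a limit. It always is in characteristic zero, and it can fail to be in every positive characteristic.
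\end{abstract}

\maketitle

\section{Introduction}

For a line bundle $L$ on a proper scheme $X$ of dimension $d$ over a field, put
\[
\hat h^i(X,L)=\limsup_{n\to\infty}\frac{h^i(X,L^n)}{n^d/d!},\qquad
\check h^i(X,L)=\liminf_{n\to\infty}\frac{h^i(X,L^n)}{n^d/d!},\qquad
\vol(L)=\hat h^0(X,L).
\]
In a flat family each function $h^i(X_t,L_t^n)$ is upper semicontinuous. The locus where it jumps depends on $n$, so semicontinuity of the asymptotic invariants does not follow formally.

\subsection*{Previous results}
Jiao \cite{Jiao} proved that $t\mapsto\vol(L_t)$ is Zariski upper semicontinuous for a flat projective morphism of varieties with reduced and irreducible fibres, over an algebraically closed field of characteristic zero. He deduced this from his main theorem: the generic volume is the infimum of the volumes over any dense subset of the base. His proof uses Fujita approximation and the orthogonality estimate. It is specific to $h^0$ and does not bound the size of the jumping loci. For related results on K\"ahler families see \cite{Bou,HLR}.

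The functions $\hat h^i$ were introduced by K\"uronya \cite{Kur}. He proved their continuity on the N\'eron--Severi space and pointed out that it was unknown whether $\hat h^i=\check h^i$ for $i\ge1$. For $i=0$ this equality holds on generically reduced proper schemes by Cutkosky \cite[Theorem 10.7]{Cut}, and on all proper schemes by recent work of Li \cite{Li}. For $i>0$, Li reduces the question to reduced schemes and records that it is open even for projective varieties.

On a fixed variety, Yuan and Zhang \cite{YZ} proved an explicit upper bound of the form $h^0(L^n)\le \vol(L)n^d/d!+O(n^{d-1})$. In characteristic zero, lower bounds on a fixed variety can be obtained from the multiplier ideal method of \cite{DEL}.

\subsection*{New results}
The dimension of a coherent sheaf means the dimension of its support. In Theorems \ref{A} and \ref{B} we fix the following data:
\begin{itemize}
\item a proper morphism $X\to T$ of Noetherian schemes;
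\item line bundles $L_1,\dots,L_r$ and a coherent sheaf $G$ on $X$;
\item an integer $d\ge1$ such that $\dim G_t\le d$ for every $t\in T$, closed or not.
\end{itemize}
For $m\in\ZZ^r$ put $|m|=\sum|m_j|$, $\ang m=1+2|m|$, and
\[
h^i_t(m)=\dim_{\kappa(t)}H^i\bigl(X_t,(G\otimes L_1^{m_1}\otimes\dots\otimes L_r^{m_r})_t\bigr).
\]
For $\xi\in\RR^r$, let $\hat h^i_t(\xi)$ and $\check h^i_t(\xi)$ be the upper and lower limits of $d!\,s^{-d}h^i_t(\lfloor s\xi\rfloor)$ as the real number $s$ tends to infinity. Put $\vol_t=\hat h^0_t$. When $G=\cO_X$ and $\dim X_t=d$, these are the invariants above, extended continuously to $\RR$-divisors; this follows from Theorem \ref{B}(1).

\begin{mainthm}[Semicontinuity]\label{A}
Suppose that $G$ is flat over $T$. The following functions of $(t,\xi)$ are upper semicontinuous on $T\times\RR^r$, for the product of the Zariski and Euclidean topologies:
\begin{enumerate}
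\item[(a)] $\vol_t(\xi)$;
\item[(b)] $\check h^i_t(\xi)$, for every $i$;
\item[(c)] $\hat h^i_t(\xi)$, for every $i$, provided that only finitely many primes occur as residue characteristics of $T$ (for instance, if $T$ is a scheme over a field).
\end{enumerate}
If $T$ is irreducible and $\xi$ is fixed, the value of each of these functions at the generic point is its infimum over any dense subset of $T$.
\end{mainthm}

Part (a) contains both theorems of \cite{Jiao}; see Remark \ref{psef}. It allows reducible and non-reduced fibres, and positive or mixed characteristic. Theorem \ref{A} follows from uniform estimates that need no flatness.

\begin{mainthm}[Uniform estimates and existence of limits]\label{B}
There is a constant $C$ such that the following hold for all $t\in T$, all $i$, and all $m,m'\in\ZZ^r$.
\begin{enumerate}
\item $h^i_t(m)\le C\ang m^d$ and $|h^i_t(m)-h^i_t(m')|\le C|m-m'|\max(\ang m,\ang{m'})^{d-1}$.
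\item If $\chr\kappa(t)=p>0$, then $|q^{-d}h^i_t(qm)-h^i_t(m)|\le C\ang m^{d-1}$ for every power $q$ of $p$.
\item If $\chr\kappa(t)=0$, then $\lim_{n\to\infty} n^{-d}h^i_t(nm)$ exists and is at most $h^i_t(m)+C\ang m^{d-1}$.
\item In every characteristic, $\lim_{n\to\infty} n^{-d}h^0_t(nm)=\vol_t(m)/d!$ and
\[
\bigl|h^0_t(m)-\vol_t(m)/d!\bigr|\le C\ang m^{d-1}.
\]
\end{enumerate}
In particular, $\hat h^i(X,L)$ is a limit for every $i$ and every line bundle $L$ on a proper scheme $X$ over a field of characteristic zero.
\end{mainthm}

For a single scheme, estimates such as (1) are standard \cite{Kur,BGJKM}. The exponent $d-1$ in (4) is optimal already for $\cO_{\PP^d}(1)$. Part (4) leads to a quantitative form of Jiao's theorem.

\begin{mainthm}[Size of the jumping loci]\label{C}
Let $X\to T$ be a flat projective morphism of integral schemes, of relative dimension $d\ge 1$, and let $L$ be a line bundle on $X$. Let $\eta$ be the generic point of $T$, and put
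\[
T_\varepsilon=\{t\in T:\vol(L_t)\ge\vol(L_\eta)+\varepsilon\}\qquad(0<\varepsilon\le1).
\]
In each of the following cases there is a constant $C$, independent of $\varepsilon$, with the stated property.
\begin{enumerate}
\item[(a)] If $T\subset\mathbb A^N$ is an affine variety over an algebraically closed field, then some polynomial of degree at most $C\varepsilon^{-2}$ vanishes on $T_\varepsilon$ but not on all of $T$. In particular $\#T_\varepsilon=O(\varepsilon^{-2})$ if $T$ is a curve.
\item[(b)] If $T$ is open in the spectrum of the ring of integers of a number field, then $\sum_{\mathfrak p\in T_\varepsilon}\log N\mathfrak p\le C\varepsilon^{-2}$. In particular
\[
0\le\vol(L_{\mathfrak p})-\vol(L_\eta)=O\bigl((\log N\mathfrak p)^{-1/2}\bigr).
\]
\end{enumerate}
\end{mainthm}

The hypotheses on the characteristic in Theorems \ref{A}(c) and \ref{B}(3) cannot be dropped.

\begin{mainthm}[Sharpness]\label{D}
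Let $X\subset\PP^2_\ZZ\times\PP^2_\ZZ$ be the smooth family of flag threefolds $x_0y_0+x_1y_1+x_2y_2=0$, and let $L=\cO_X(1,-1)$. For every prime $p$,
\[
\hat h^1(X_\QQ,L)=0,\qquad \check h^1(X_{\FF_p},L)=0,\qquad \hat h^1(X_{\FF_p},L)\ge\tfrac29 .
\]
Thus $\hat h^1$ need not be a limit in characteristic $p$, and it need not be upper semicontinuous over $\Spec\ZZ$.
\end{mainthm}

\subsection*{Method}
We compare a Frobenius direct image with a trivial bundle of the same rank, and bound the cohomology of the cokernel with a constant independent of $p$. The idea comes from Hilbert--Kunz theory \cite{Mon}, in particular from the uniform convergence arguments of Tucker \cite{Tuc} and Smirnov \cite{Smi}. In characteristic $p$ the resulting estimate controls only the multiples $p^em$. In characteristic zero, reduction modulo $p$ gives an upper bound at $pm$ for \emph{all} large primes $p$. Consecutive primes have ratio tending to $1$, and this forces the limit to exist.

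The unusual cohomology of the flag threefold in characteristic $p$ is classical \cite{Gri}; see also \cite{GRV}. The point of Theorem \ref{D} is its consequence for $\hat h^1$, and we give a direct proof.

We do not obtain a two-sided error term in Theorem \ref{B}(3) for general $i$, and we do not claim that the exponent $2$ in Theorem \ref{C} is optimal.

\section{A single projective variety}\label{sec:single}

In this section $k$ is an algebraically closed field, $X$ is a projective $k$-scheme, and $A_1,\dots,A_r$ are very ample line bundles on $X$. Let $\be_1,\dots,\be_r$ be the standard basis of $\ZZ^r$. For a coherent sheaf $G$ put
\[
G(m)=G\otimes A_1^{m_1}\otimes\dots\otimes A_r^{m_r},\qquad
\bh(G)=(h^i(X,G))_{i\ge0},\qquad
\|G\|_e=\max_{|m|\le e}|\bh(G(m))|,
\]
where $|\cdot|$ is the $\ell^1$-norm. For an exact sequence $0\to G'\to G\to G''\to0$, the long exact sequence gives
\begin{equation}\label{les}
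\begin{gathered}
|\bh(G)-\bh(G')|\le|\bh(G'')|\le|\bh(G)|+|\bh(G')|,\\
|\bh(G)-\bh(G'')|\le|\bh(G')|.
\end{gathered}
\end{equation}
The important feature of the next lemma is that its bounds depend on $G$ only through the factor $\|G\|_e$.

\begin{lemma}\label{growth}
Let $e\ge0$ and $\dim G\le e$. For all $m,m'\in\ZZ^r$,
\begin{align}
|\bh(G(m))|&\le\ang m^e\|G\|_e,\label{gr}\\
|\bh(G(m))-\bh(G(m'))|&\le2|m-m'|\max(\ang m,\ang{m'})^{e-1}\|G\|_e.\label{lip}
\end{align}
\end{lemma}

\begin{proof}
We use induction on $e$. If $e=0$, then $G(m)\cong G$. Let $e\ge1$. For each $j$ choose a section of $A_j$ that vanishes at no associated point of $G$. It gives an exact sequence
\[
0\to G(-\be_j)\to G\to G_j\to0
\]
with $\dim G_j\le e-1$. By \eqref{les}, $\|G_j\|_{e-1}\le2\|G\|_e$. By \eqref{les} and induction,
\[
|\bh(G(m))-\bh(G(m-\be_j))|\le|\bh(G_j(m))|\le2\ang m^{e-1}\|G\|_e .
\]
The points $m$ and $m'$ are joined by a lattice path of length $|m-m'|$ inside the ball of radius $\max(|m|,|m'|)$: first make the steps that decrease the norm, then those that increase it. Summing along this path proves \eqref{lip}. Taking $m'=0$ gives \eqref{gr}, since $1+2|m|\ang m^{e-1}\le\ang m^e$.
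\end{proof}

\begin{prop}\label{key}
Suppose that $X$ is integral of dimension $d\ge1$. Write $\bh(m)=(h^i(m))_i$ for $\bh(\cO_X(m))$, and put $B=2(4d)^d\|\cO_X\|_d$. The following hold for all $m\in\ZZ^r$.
\begin{enumerate}
\item[(a)] If $\chr k=p>0$ and $q$ is a power of $p$, then $|q^{-d}\bh(qm)-\bh(m)|\le B\ang m^{d-1}$.
\item[(b)] If $\chr k=0$, then $\lim_n n^{-d}h^i(nm)$ exists and is at most $h^i(m)+B\ang m^{d-1}$.
\item[(c)] In every characteristic, $|h^0(m)-\lim_n n^{-d}h^0(nm)|\le B\ang m^{d-1}$.
\end{enumerate}
\end{prop}

The limit in (c) exists because the volume of a line bundle on a projective variety is a limit in any characteristic \cite[Theorem 10.7]{Cut}.

\begin{proof}
(a) Put $N=\|\cO_X\|_d$ and $K=k(X)$. Fix a nonzero section $s_0$ of $A_1$. The ratios $s/s_0$ with $s\in H^0(X,A_1)$ generate $K$ over $k$, so their differentials span $\Omega_{K/k}$. Choose $x_j=s_j/s_0$, for $1\le j\le d$, whose differentials form a basis. Since $k$ is perfect, the $x_j$ form a $p$-basis of $K$. Hence the $q^d$ monomials $x^\alpha$ with $0\le\alpha_j<q$ form a basis of $K$ over $K^q$.

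Let $F\colon X\to X$ be the absolute $q$-power Frobenius, which is finite, and let $E=F_*(A_1^{qd})$. Each $s_0^{qd}x^\alpha$ is a global section of $A_1^{qd}$, hence of $E$. These sections form a basis of $E$ at the generic point. As $X$ is integral, we obtain an exact sequence
\begin{equation}\label{frob}
0\to\cO_X^{\oplus q^d}\to E\to Q\to0,\qquad \dim Q\le d-1 .
\end{equation}
By the projection formula and the perfectness of $k$,
\[
\bh(E(m))=\bh(qm+qd\be_1).
\]
If $|m|\le d-1$, then $\ang{qm+qd\be_1}\le q(4d-1)$. So \eqref{les} and \eqref{gr} give
\[
\|Q\|_{d-1}\le q^dN+q^d(4d-1)^dN\le(4d)^dq^dN .
\]
Now let $m$ be arbitrary. Twist \eqref{frob} by $m$ and apply \eqref{gr} to $Q$:
\[
|\bh(qm+qd\be_1)-q^d\bh(m)|\le|\bh(Q(m))|\le(4d)^dq^dN\ang m^{d-1}.
\]
Both $\ang{qm}$ and $\ang{qm+qd\be_1}$ are at most $q(1+2d)\ang m$. So \eqref{lip} gives
\[
|\bh(qm+qd\be_1)-\bh(qm)|\le2qd\bigl(q(1+2d)\ang m\bigr)^{d-1}N\le(4d)^dq^dN\ang m^{d-1}.
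\]
Adding the last two inequalities proves (a).

(b) Choose a model of $(X,A_1,\dots,A_r)$ over a finitely generated $\ZZ$-subalgebra $R\subset k$. We may assume that it is flat and projective, that its fibres are geometrically integral of dimension $d$, and that the $A_j$ are relatively very ample. Write $\bh_s(m)$ for the cohomology vector on the geometric fibre over $s\in\Spec R$. By the semicontinuity theorem, $h^i_s(m)\ge h^i(m)$ for all $s$, $i$ and $m$.

For a finite set $\Sigma\subset\ZZ^r$, choose a nonempty open set $U_\Sigma\subset\Spec R$ on which $\bh_s(m')=\bh(m')$ whenever $m'\in\Sigma$ or $|m'|\le d$. The geometric fibres over $U_\Sigma$ have the same constant $B$ as $X$. By Chevalley's theorem, $U_\Sigma$ has a point of residue characteristic $p$ for all but finitely many primes $p$.

Fix $m$. For each large prime $p$, apply (a) with $q=p$ at a point $s\in U_{\{m\}}$ of characteristic $p$. This gives
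\begin{equation}\label{primes}
p^{-d}h^i(pm)\le p^{-d}h^i_s(pm)\le h^i_s(m)+B\ang m^{d-1}=h^i(m)+B\ang m^{d-1}.
\end{equation}
Put $a_n=n^{-d}h^i(nm)$ and $\lambda(m)=\limsup_n a_n$. By Lemma \ref{growth}, the sequence $a_n$ is bounded, and
\begin{equation}\label{slow}
a_n-a_{n'}\to0\quad\text{whenever } n\to\infty \text{ and } n'/n\to1 .
\end{equation}
By the prime number theorem we may take $n'$ to be the largest prime not exceeding $n$. Then \eqref{primes} yields
\begin{equation}\label{onesided}
\lambda(m)\le h^i(m)+B\ang m^{d-1}\qquad\text{for every }m\in\ZZ^r .
\end{equation}
Taking $n'=l\lfloor n/l\rfloor$ in \eqref{slow} shows that $\lambda(lm)=l^d\lambda(m)$ for every integer $l\ge1$. Apply \eqref{onesided} to $lm$ and divide by $l^d$:
\[
\lambda(m)\le a_l+B\ang m^{d-1}/l .
\]
Hence $\limsup a_n\le\liminf a_l$. So the limit exists, and \eqref{onesided} is the required bound.

(c) In characteristic $p$, let $q\to\infty$ in (a). In characteristic zero, fix $m$ and $n\ge1$, and choose $s\in U_{\{m,nm\}}$ of positive characteristic. Put $v=\lim_l l^{-d}h^0_s(lm)$. The case already proved gives
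\[
|h^0(m)-v|\le B\ang m^{d-1},\qquad |h^0(nm)-n^dv|\le B\ang{nm}^{d-1}.
\]
Thus $|h^0(m)-n^{-d}h^0(nm)|\le B(1+1/n)\ang m^{d-1}$. Now let $n\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{B}}

Regard (1)--(4) as properties of a family of functions $h^i_t\colon\ZZ^r\to\RR_{\ge0}$, where $\vol_t(m)/d!$ in (4) stands for the limit. These properties are preserved by finite sums. They are also preserved if $h^i_t(m)$ is changed by $O(\ang m^{d-1})$, uniformly in $t$ and $i$. For (1), use that distinct lattice points have distance at least $1$. For (2)--(4), use that $n^{-d}\ang{nm}^{d-1}\le\ang m^{d-1}/n$.

We argue by induction on $d$, for all families at once. We may therefore use the following fact.
\begin{itemize}
\item[$(*)$] In any family with $\dim G_t\le d-1$ for all $t$, we have $h^i_t(m)=O(\ang m^{d-1})$ uniformly in $t$.
\end{itemize}
For $d\ge2$ this is part of the induction hypothesis. For $d=1$ the support of $G$ is finite over $T$, so $h^0_t(m)=h^0_t(0)$ is bounded and the higher cohomology vanishes.

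\subsection*{Reduction to the geometric generic fibre}
By Noetherian induction it suffices to assume that $T$ is integral and affine, and to prove the theorem over some nonempty open subset of $T$. Let $k$ be an algebraic closure of the function field of $T$. It is the union of its finitely generated $\cO(T)$-subalgebras $R$. The image of $\Spec R\to T$ contains a nonempty open set, and dimensions of cohomology groups are invariant under field extension. So it suffices to prove the theorem after base change to one such $R$.

We use the standard results on spreading out \cite[IV, \S\S8--9]{EGA}. Any finite collection of proper $k$-schemes, morphisms, coherent sheaves, line bundles and homomorphisms has a model over some $R$. Two models become isomorphic after enlarging $R$. After inverting a nonzero element of $R$, any finitely many coherent sheaves on the models are flat over $R$ and have fibres of constant dimension.

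Let $G$ be a coherent sheaf of dimension at most $d$ on a proper $k$-scheme equipped with $r$ line bundles. Call $G$ \emph{good} if some model of these data satisfies (1)--(4). This property persists when $R$ is enlarged, and direct sums of good sheaves are good. We must show that every $G$ is good. We use two rules.

\medskip
\noindent\textbf{Rule 1.} \emph{If $G\to G'$ has kernel and cokernel of dimension less than $d$, then $G$ is good if and only if $G'$ is good.}

Choose a model in which the two sheaves and the kernel, image and cokernel are flat over $R$, with fibres of constant dimension. The two associated short exact sequences remain exact on every fibre. By \eqref{les} and $(*)$, the cohomology functions of $G$ and $G'$ differ by $O(\ang m^{d-1})$, uniformly on $\Spec R$.

\medskip
\noindent\textbf{Rule 2.} \emph{Let $g\colon Y\to X$ be a morphism of proper $k$-schemes, and equip $Y$ with the pullbacks of the line bundles on $X$. Let $G$ be a coherent sheaf on $Y$ with $\dim G\le d$ and $\dim R^jg_*G<d$ for $j>0$. Then $G$ is good if and only if $g_*G$ is good.}

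Choose a model in which $G$ and all the $R^jg_*G$ are flat over the base, with fibres of constant dimension. Over an affine open subset of the target, these direct images are the cohomology of a bounded \v Cech complex of flat $R$-modules. That cohomology is flat, so its formation commutes with every base change of $R$. On each fibre, the projection formula, the Leray spectral sequence and $(*)$ now show that the cohomology functions of $G$ and $g_*G$ differ by $O(\ang m^{d-1})$, uniformly on $\Spec R$.

\medskip
For the rest of this section, $X$ denotes a proper $k$-scheme with line bundles $L_1,\dots,L_r$.

\subsection*{Step 1: $X$ is integral and projective of dimension $d$, and $G=\cO_X$}
Write $L_j=A_j\otimes A_0^{-1}$ with $A_0,\dots,A_r$ very ample. Choose a flat projective model with geometrically integral fibres on which the $A_j$ are relatively very ample. Shrink the base so that the number $\|\cO\|_d$, formed with respect to $A_0,\dots,A_r$, is the same on all geometric fibres. Apply Lemma \ref{growth} and Proposition \ref{key} to these fibres, at the points $(-\sum m_j,m_1,\dots,m_r)\in\ZZ^{r+1}$. This linear substitution at most doubles norms, so (1)--(4) follow.

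\subsection*{Step 2: $X$ is integral of dimension $d$}
By Chow's lemma there is a birational morphism $g\colon Y\to X$ with $Y$ integral and projective. Step 1 and Rule 2 show that $g_*\cO_Y$ is good. By Rule 1, so is $\cO_X$.

If $G$ has rank $\rho$, choose an isomorphism $G\cong\cO_X^{\oplus\rho}$ over a dense open set. Extend its graph to a coherent subsheaf of $G\oplus\cO_X^{\oplus\rho}$. Rule 1, applied to the two projections, shows that $G$ is good.

\subsection*{Step 3: $X$ is irreducible of dimension $d$}
Let $Z=X_{\rm red}$. As in \cite[\S3]{Li}, we take the closure of the graph of a generic retraction onto $Z$. We do so inside a torsor, so that the line bundles also become pullbacks from $Z$.

Let $P\to X\times_k Z$ be the $\mathbb G_m^r$-torsor of $r$-tuples of isomorphisms
\[
\mathrm{pr}_1^*L_j\xrightarrow{\ \sim\ }\mathrm{pr}_2^*(L_j|_Z),\qquad 1\le j\le r.
\]
The diagonal and the identity isomorphisms define a section $\iota\colon Z\to P$ of the separated morphism $P\to Z$. So $\iota$ is a closed immersion.

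Choose a nonempty affine open set $U\subset X$ with $U_{\rm red}$ smooth over $k$. The part of $P$ lying over $X\times U_{\rm red}$ is smooth over $X$. By the infinitesimal lifting property, $\iota|_{U_{\rm red}}$ extends to a section $\sigma\colon U\to P$ of $P\to X$ over $U$.

Let $X'\subset P$ be the scheme-theoretic closure of $\sigma(U)$. Then $X'_{\rm red}=\iota(Z)$, so $X'$ is proper over $k$. The projections $a\colon X'\to X$ and $b\colon X'\to Z$ are proper and bijective, hence finite. Moreover $a$ is an isomorphism over $U$, and $a^*L_j\cong b^*(L_j|_Z)$ by the definition of $P$.

By Step 2, $b_*a^*G$ is good. By Rule 2, first $a^*G$ and then $a_*a^*G$ are good. Rule 1, applied to $G\to a_*a^*G$, shows that $G$ is good.

\subsection*{Step 4: the general case}
By Rule 2 we may replace $X$ by the scheme-theoretic support of $G$, so that $\dim X\le d$. Choose disjoint irreducible open neighbourhoods of the generic points of the $d$-dimensional components. Let $X_1,\dots,X_l$ be their scheme-theoretic closures. The map $G\to\bigoplus_jG|_{X_j}$ has kernel and cokernel of dimension less than $d$. Its target is good by Step 3 and Rule 2, so $G$ is good by Rule 1. This proves Theorem \ref{B}.\qed

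\section{Proof of Theorem \ref{A}}

By Theorem \ref{B}(1), the functions $\hat h^i_t$ and $\check h^i_t$ are finite and locally Lipschitz on $\RR^r$, uniformly in $t$. It therefore suffices to prove upper semicontinuity in $t$ for fixed $\xi$ and $i$. For real $s\ge1$ put
\[
u_s(t)=d!\,s^{-d}h^i_t(\lfloor s\xi\rfloor).
\]
Since $G$ is flat, each $u_s$ is upper semicontinuous \cite[III, 7.7.5]{EGA}.

Let $m=\lfloor s\xi\rfloor$ and let $n\ge1$ be an integer. Then $|\lfloor ns\xi\rfloor-nm|\le rn$, so Theorem \ref{B}(1) gives
\[
u_{ns}(t)=d!\,s^{-d}\,n^{-d}h^i_t(nm)+O(1/s),
\]
uniformly in $t$, $n$ and $s$. By Theorem \ref{B}(2) and (3), there is a constant $C'$, independent of $t$ and $s$, such that
\begin{align}
|u_{qs}(t)-u_s(t)|&\le C'/s&&\text{if $\chr\kappa(t)=p$ and $q$ is a power of $p$},\label{up}\\
\limsup_{n\to\infty} u_{ns}(t)&\le u_s(t)+C'/s&&\text{if }\chr\kappa(t)=0.\notag
\end{align}
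In both cases $\check h^i_t(\xi)\le u_s(t)+C'/s$ for all $s\ge 1$. By the definition of the lower limit it follows that
\[
\check h^i_t(\xi)=\inf_{s\ge1}\bigl(u_s(t)+C'/s\bigr).
\]
An infimum of upper semicontinuous functions is upper semicontinuous. This proves (b).

By Theorem \ref{B}, we have $\hat h^i_t=\check h^i_t$ on $\ZZ^r$ if $i=0$ or $\chr\kappa(t)=0$. By homogeneity and continuity the same holds on $\RR^r$. So (a) follows from (b).

For (c), let $V(p)\subset T$ be the closed set of points of residue characteristic $p$. For $N\ge1$ put
\[
M_N(t)=\sup_{N\le s\le pN}u_s(t).
\]
The vector $\lfloor s\xi\rfloor$ takes finitely many values on this interval. So $M_N$ is the maximum of finitely many positive multiples of functions $t\mapsto h^i_t(m)$, and it is upper semicontinuous.

Let $t\in V(p)$. Every real number at least $N$ has the form $qs$ with $q$ a power of $p$ and $s\in[N,pN]$. Hence \eqref{up} gives $\hat h^i_t(\xi)\le M_N(t)+C'/N$. Letting $q\to\infty$ in \eqref{up} for each such $s$ gives $\hat h^i_t(\xi)\ge M_N(t)-C'/N$. Thus on $V(p)$ the function $\hat h^i_t(\xi)$ is a uniform limit of upper semicontinuous functions, and so is upper semicontinuous there.

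Finally, $\hat h^i_t\ge\check h^i_t$ everywhere, with equality in characteristic zero. So for $c\in\RR$,
\[
\{t:\hat h^i_t(\xi)\ge c\}=\{t:\check h^i_t(\xi)\ge c\}\cup\bigcup_p\{t\in V(p):\hat h^i_t(\xi)\ge c\}.
\]
Under the hypothesis of (c), this is a finite union of closed sets.

The last assertion holds for any upper semicontinuous function $\phi$ on an irreducible space with generic point $\eta$. Indeed, if $T'$ is dense, the closed sets $\{\phi\ge\phi(\eta)\}$ and $\{\phi\ge\inf_{T'}\phi\}$ are both dense, so both equal $T$.\qed

\begin{remark}\label{psef}
In \cite{Jiao} the volume of a divisor that is not pseudo-effective is defined to be $-\infty$. Theorem \ref{A} gives semicontinuity for this convention too. In a flat projective family of $d$-dimensional varieties with relatively ample $H$, the divisor $D_t$ is pseudo-effective if and only if $\vol(D_t+\gamma H_t)\ge\gamma^d(H_t^d)$ for all $\gamma>0$. Since $(H_t^d)$ is locally constant, this is a closed condition on $t$.
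\end{remark}

\section{Proof of Theorem \ref{C}}

In case (a), let $k$ be the ground field and $e=\dim T$. We may assume $e\ge1$, and we put $\Lambda=k[y_1,\dots,y_e]$. In case (b), put $\Lambda=\ZZ$. The \emph{size} of a nonzero element of $\Lambda$ is its degree in case (a), and the logarithm of its absolute value in case (b). Removing a fixed proper closed subset of $T$ affects only the constant $C$.

Choose a dominant, generically \'etale morphism $\pi\colon T\to\Spec\Lambda$. After shrinking $T$, it is finite \'etale onto $T^0=\Spec\Lambda[1/g]$ for some $g\ne0$. Each geometric fibre of $X\to T^0$ is a disjoint union of $\deg\pi$ geometric fibres of $X\to T$. So the jump of the volume at a geometric point of $T^0$ is the sum of the jumps at the points above it. These jumps are nonnegative, so $T_\varepsilon\subset\pi^{-1}(T^0_\varepsilon)$. Pulling back by $\pi$ multiplies degrees of polynomials, or sums of logarithms of norms, by at most a constant.

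We may therefore assume that $T=\Spec R$ with $R=\Lambda[1/g]$. We remain free to replace $g$ by a fixed multiple. Write $h^0_t(n)=h^0(X_t,L_t^n)$, and let $\mathfrak m_t$ be the maximal ideal of $\cO_{T,t}$.

\begin{lemma}\label{det}
After shrinking $T$, for every sufficiently large $n$ there is a nonzero $\Delta_n\in\Lambda$ of size $O(n^{d+1})$ such that
\[
\Delta_n\in\mathfrak m_t^{\,h^0_t(n)-h^0_\eta(n)}\qquad\text{for all }t\in T .
\]
\end{lemma}

\begin{proof}
Write $L=A\otimes H^{-1}$, where nonzero sections $a_0,\dots,a_b$ of $A$ embed $X$ in $\PP^b_R$, and nonzero sections $s_0,\dots,s_c$ generate $H$. The Koszul complex of $s_0^n,\dots,s_c^n$ gives a sequence
\begin{equation}\label{koszul}
0\to L^n\to(A^n)^{\oplus(c+1)}\to(A^n\otimes H^n)^{\oplus\binom{c+1}2}
\end{equation}
that is exact on every fibre. Its last map is $(f_j)\mapsto(f_js_l^n-f_ls_j^n)_{j<l}$. For large $n$, the $R$-module $V_n=H^0(X,A^n)^{\oplus(c+1)}$ is projective of rank $O(n^d)$, and its formation commutes with base change. It is generated by the monomials of degree $n$ in the $a_j$, placed in the various summands. Call these the standard generators.

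Choose a nonempty affine open set $U=\Spec E\subset X$ on which $a_0$ and $s_0$ do not vanish, and such that $E$ is finite and free over $R[x_1,\dots,x_d][1/w]$ for some nonzero $w\in\Lambda[x]$. To obtain it, map a suitable affine open set dominantly to $\mathbb A^d_R$ and shrink the target. The set $X\setminus U$ lies in an effective Cartier divisor. After shrinking $T$, this divisor is flat over $T$, so it cuts a Cartier divisor on every fibre. Consequently, sections of a line bundle on $X_t$ are determined by their restrictions to $U_t$. In particular $U_t\neq\emptyset$, so $w\ne0$ in $\kappa(t)[x]$.

Restrict the last map of \eqref{koszul} to $U$, and trivialize its target by $a_0^ns_0^n$. We obtain an $R$-linear map $\Phi_n\colon V_n\to E^{\oplus\binom{c+1}2}$ with
\[
\dim\ker(\Phi_n\otimes\kappa(t))=h^0_t(n)\qquad\text{for all } t\in T.
\]
Each nonzero component of the image of a standard generator is, up to sign, a product of $2n$ of the fixed elements $a_j/a_0$ and $s_j/s_0$ of $E$.

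Fix a basis of $E$ over $R[x][1/w]$. Choose a power $v$ of $gw$ that clears the denominators in the coordinates of $1\in E$ and in the multiplication matrices of these fixed elements, so that all entries lie in $\Lambda[x]$. Then $v^{2n+1}\Phi_n$ sends the standard generators to vectors over $\Lambda[x]$. Their nonzero coefficients have size $O(n)$, because they arise from products of $2n$ matrices taken from a fixed finite set. In case (a) this uses subadditivity of the degree in $y$. In case (b) it uses submultiplicativity of the sum of the absolute values of all coefficients.

Let $M_n$ be the finite matrix over $\Lambda$ whose columns list the coefficients of these vectors. The element $v$ is a unit in $E$, and $\kappa(t)[x]$ injects into $\kappa(t)[x][1/w]$. Hence
\[
\rk M_n(t)=\rk V_n-h^0_t(n)\qquad\text{for all }t\in T.
\]
Let $\rho=\rk M_n(\eta)=O(n^d)$. Let $\Delta_n$ be a nonzero $\rho\times\rho$ minor, with $\Delta_n=1$ if $\rho=0$. Its size is at most $O(\rho n)+\log\rho!=O(n^{d+1})$. At $t$, the corresponding square matrix has corank at least $h^0_t(n)-h^0_\eta(n)$. A square matrix over a local ring whose reduction has corank at least $j$ has determinant in the $j$th power of the maximal ideal. This proves the lemma.
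\end{proof}

By Theorem \ref{B}(4) there is a constant $C_1$ such that
\[
h^0_t(n)-h^0_\eta(n)\ge\varepsilon n^d/d!-C_1n^{d-1}\qquad(t\in T_\varepsilon,\ n\ge1).
\]
Take $n=\lceil C_2/\varepsilon\rceil$, where $C_2$ is a sufficiently large constant. Then Lemma \ref{det} applies, and $\Delta_n$ vanishes to order at least
\[
\mu=\frac{\varepsilon n^d}{2\cdot d!}
\]
at every point of $T_\varepsilon$. The size of $\Delta_n$ divided by $\mu$ is $O(n/\varepsilon)=O(\varepsilon^{-2})$.

In case (b) we get $\mu\sum_{p\in T_\varepsilon}\log p\le\log|\Delta_n|$, which is the required bound. For the estimate at a single prime, take $\varepsilon$ equal to the jump at that prime. This covers all primes with a nonzero jump except the finitely many in $T_1$.

In case (a), enlarge $C_2$ so that $\mu\ge e$, and put $j=\lfloor\mu/e\rfloor\ge\mu/(2e)$. The set $T_\varepsilon$ is closed in $T$ by Theorem \ref{A}, and we may assume that it is nonempty. Let $I\subset k[y_0,\dots,y_e]$ be the radical homogeneous ideal of its closure in $\PP^e$. The homogenization of $\Delta_n$ lies in the symbolic power $I^{(ej)}$.

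We now use the theorem of Ein--Lazarsfeld--Smith and Hochster--Huneke \cite{ELS,HH}: in a regular ring containing a field, a radical ideal $I$ whose minimal primes have height at most $e$ satisfies $I^{(ej)}\subset I^j$. It follows that $I$ contains a nonzero form of degree at most $(\deg\Delta_n)/j=O(\varepsilon^{-2})$. Its dehomogenization is the required polynomial. The statement for curves follows from B\'ezout's theorem.\qed

\section{Proof of Theorem \ref{D}}

Work first over $k=\FF_p$, and let $q>1$ be a power of $p$. Put $\omega=\sum x_jy_j$ and $S=k[x_0,x_1,x_2]$. Let $E=\bigoplus_bH^2(\PP^2,\cO(b))$. This is the graded $k[y_0,y_1,y_2]$-module with basis the Laurent monomials in which all three exponents are negative. For $b<0$, the sequence
\[
0\to\cO(a-1,b-1)\xrightarrow{\ \omega\ }\cO(a,b)\to\cO_X(a,b)\to0
\]
on $\PP^2\times\PP^2$ and the K\"unneth formula give
\begin{equation}\label{H1}
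H^1(X,\cO_X(a,b))=\ker\bigl(\omega\colon S_{a-1}\otimes E_{b-1}\to S_a\otimes E_b\bigr).
\end{equation}

Let $W=k[y_0,y_1,y_2]/(y_0^q,y_1^q,y_2^q)$. Multiplication by $(y_0y_1y_2)^{-q}$ embeds $W$ in $E$ as a submodule and sends $W_j$ into $E_{j-3q}$. It identifies $W_{2q-2}$ with $E_{-q-2}$, since three positive integers with sum $q+2$ are each at most $q$.

For $0\le v\le q-1$ and $u\ge-1$, consider the following sequence on $\PP^2=\operatorname{Proj}S$:
\begin{multline*}
0\to\cO(u-1)\otimes W_{v-1}\xrightarrow{\ \omega\ }\cO(u)\otimes W_v\\
\xrightarrow{\ \omega^{q-1}\ }\cO(u+q-1)\otimes W_{v+q-1}\xrightarrow{\ \omega\ }\cO(u+q)\otimes W_{v+q}.
\end{multline*}
We claim that it is exact. On the chart $x_0\neq0$ put $z=\omega/x_0$. Since $q$ is a power of the characteristic,
\[
\cO\otimes W=\cO[z,y_1,y_2]/(z^q,y_1^q,y_2^q).
\]
In this algebra the kernel of $z$ is the image of $z^{q-1}$, and the kernel of $z^{q-1}$ is the image of $z$. In particular $z$ is injective in degrees less than $q-1$. The other charts are symmetric, so the claim follows.

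As $H^1(\PP^2,\cO(u-1))=0$, the sequence remains exact on global sections. The kernel of its last map on global sections therefore has dimension
\[
\binom{u+2}2\binom{v+2}2-\binom{u+1}2\binom{v+1}2=\frac{(u+1)(v+1)(u+v+2)}2 .
\]
Comparing with \eqref{H1}, we obtain
\begin{equation}\label{flag}
h^1\bigl(X,\cO_X(u+q,v-2q)\bigr)\ge\frac{(u+1)(v+1)(u+v+2)}2,
\end{equation}
with equality if $v=q-1$.

Take $n=\lfloor3q/2\rfloor$, $u=n-q$ and $v=2q-n$. Then \eqref{flag} gives $h^1(X,L^n)\ge q^3/8$. Letting $q\to\infty$,
\[
\hat h^1(X_{\FF_p},L)\ge 3!\cdot\frac18\cdot\Bigl(\frac23\Bigr)^3=\frac29 .
\]

Next take $u=-1$ and $v=q-1$. The equality case of \eqref{flag} gives $H^1(X,\cO_X(q-1,-q-1))=0$. Theorem \ref{B}(1), applied to $\cO_X(1,0)$ and $\cO_X(0,1)$, then gives $h^1(X_{\FF_p},L^q)=O(q^2)$. Hence $\check h^1(X_{\FF_p},L)=0$.

Finally, $h^1(X_\QQ,L^q)\le h^1(X_{\FF_p},L^q)$ by semicontinuity, so $\check h^1(X_\QQ,L)=0$. By Theorem \ref{B}(3), $\hat h^1(X_\QQ,L)=0$.\qed

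\begin{remark}
Three is the smallest dimension in which $\hat h^i$ can fail to be a limit on a projective variety $X$. In dimension $d$ we have $h^d(L^n)=h^0(\omega_X\otimes L^{-n})$, where $\omega_X$ is the dualizing sheaf. So Theorem \ref{B}(4) shows that $\hat h^0$ and $\hat h^d$ are limits. For $d=2$, the remaining case $i=1$ follows because $\chi(L^n)$ is a polynomial in $n$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002), 1043--1063.

\bibitem{BGJKM} J. I. Burgos Gil, W. Gubler, P. Jell, K. K\"unnemann and F. Martin, \emph{Differentiability of non-archimedean volumes and non-archimedean Monge--Amp\`ere equations} (with an appendix by R. Lazarsfeld), Algebr. Geom. \textbf{7} (2020), 113--152.

\bibitem{Cut} S. D. Cutkosky, \emph{Asymptotic multiplicities of graded families of ideals and linear series}, Adv. Math. \textbf{264} (2014), 55--113.

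\bibitem{DEL} J.-P. Demailly, L. Ein and R. Lazarsfeld, \emph{A subadditivity property of multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem{ELS} L. Ein, R. Lazarsfeld and K. E. Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. \textbf{144} (2001), 241--252.

\bibitem{GRV} Z. Gao, C. Raicu and K. VandeBogert, \emph{Some questions arising from the study of cohomology on flag varieties}, arXiv:2308.04334.

\bibitem{Gri} W. L. Griffith, Jr., \emph{Cohomology of flag varieties in characteristic $p$}, Illinois J. Math. \textbf{24} (1980), 452--461.

\bibitem{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} III, IV, Publ. Math. IH\'ES (1961--1967).

\bibitem{HLR} C. D. Hacon, Y. Li and S. Rao, \emph{On pseudo-effectivity and volumes of adjoint classes in K\"ahler families with projective central fiber}, arXiv:2602.04158.

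\bibitem{HH} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem{Jiao} J. Jiao, \emph{The volume function is upper semicontinuous on families of divisors}, arXiv:2504.16676.

\bibitem{Kur} A. K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. \textbf{128} (2006), 1475--1519.

\bibitem{Li} W. Li, \emph{Asymptotic cohomological functions and volumes on proper schemes}, arXiv:2607.09021.

\bibitem{Mon} P. Monsky, \emph{The Hilbert--Kunz function}, Math. Ann. \textbf{263} (1983), 43--49.

\bibitem{Smi} I. Smirnov, \emph{Upper semi-continuity of the Hilbert--Kunz multiplicity}, Compos. Math. \textbf{152} (2016), 477--488.

\bibitem{Tuc} K. Tucker, \emph{$F$-signature exists}, Invent. Math. \textbf{190} (2012), 743--765.

\bibitem{YZ} X. Yuan and T. Zhang, \emph{Effective bounds of linear series on algebraic varieties and arithmetic varieties}, arXiv:1401.5772.

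\end{thebibliography}

\end{document}
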